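\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dom}{dom}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\OO}{\mathrm O}

\begin{document}
\title[Lattices in infinite dimension]{Finitely generated lattices in infinite dimensional symmetric spaces of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the infinite dimensional symmetric spaces of the groups $\OO_\K(p,\infty)$ have uniform lattices, that is, discrete groups of isometries with coarsely dense orbits. The free group on three generators is such a lattice in every rank $p$. For $p\geq2$ the quotient is a manifold with positive injectivity radius and arbitrarily small diameter. The rigidity theorems of Mostow and Margulis therefore fail for lattices in these spaces.
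\end{abstract}
\maketitle

\section{Introduction}

Much of the theory of non-positive curvature survives when local compactness is replaced by finiteness of the rank. P.-E.~Caprace and A.~Lytchak developed the geometry at infinity of CAT(0) spaces of finite telescopic dimension \cite{CL}. U.~Bader, B.~Duchesne and J.~L\'ecureux then constructed Furstenberg maps, the basic tool of superrigidity, for such targets \cite{BDL}.

The main Riemannian examples of infinite dimension are the symmetric spaces
\[X_p(\K)=\OO_\K(p,\infty)/\bigl(\OO_\K(p)\times\OO_\K(\infty)\bigr),\qquad \K=\R,\ \mathbb C\text{ or }\mathbb H.\]
Their study, and that of their discrete groups of isometries, was proposed by M.~Gromov \cite[\S6]{Gr}. The space $X_p(\K)$ has rank $p$, its boundary is a spherical building and its asymptotic cones are Euclidean buildings \cite{D1}. As a target for actions of classical lattices, it satisfies superrigidity theorems \cite{D2,DLP}.

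This paper asks whether $X_p(\K)$ has lattices of its own, and whether they are rigid. We call a subgroup of $\OO_\K(p,\infty)$ a \emph{uniform lattice} if it is discrete for the topology of pointwise convergence and every point of $X_p(\K)$ is within a bounded distance of a given orbit. In finite dimension this is the usual notion. To our knowledge no example was known in infinite dimension, even for $p=1$. Our main result gives finitely generated ones.

\begin{theorem}\label{main}
Let $p\geq1$ and $\varepsilon>0$. The group $\OO_\K(p,\infty)$ contains a discrete subgroup $\Gamma$, free on three generators, whose orbits are $\varepsilon$-dense in $X_p(\K)$. If $p\geq2$, there is moreover $c>0$ such that
\[d(x,\gamma x)\geq c\qquad\text{for all }x\in X_p(\K)\text{ and }\gamma\in\Gamma\setminus\{1\}.\]
If $p=1$, such a bound holds for a normal subgroup $\Gamma_0$ with $\Gamma/\Gamma_0\cong\Z$, whose orbits are still $\varepsilon$-dense.
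\end{theorem}

\begin{corollary}\label{manifolds}
Let $p\geq2$ and $\varepsilon>0$. There are uncountably many pairwise non-isometric complete Riemannian Hilbert manifolds with universal cover $X_p(\K)$ which have positive injectivity radius, have diameter at most $\varepsilon$, and are homotopy equivalent to a bouquet of three circles.
\end{corollary}

Thus a lattice determines neither the quotient, nor the rank, nor the field, so Mostow rigidity \cite{Mo} fails. A free group maps onto $\Z$ and acts freely on a tree, so the superrigidity and normal subgroup theorems of G.~Margulis \cite{Ma} fail as well. The actions in Theorem \ref{main} have no invariant flat. By \cite[Theorem 1.1]{BDL}, the Poisson boundary of a single free group therefore carries Furstenberg maps for lattice actions of every rank.

Discrete groups in infinite dimensional hyperbolic spaces have mostly been obtained from convex cocompact representations, see \cite{BIM,MP,Xu}. Their limit sets are compact, whereas the limit set of a lattice is the whole boundary. The closest earlier result we know is the flat one: S.~Dilworth, E.~Odell, Th.~Schlumprecht and A.~Zs\'ak constructed separated, coarsely dense additive subgroups of separable Banach spaces \cite{DOSZ}. In infinite dimension these are necessarily infinitely generated. We borrow from that setting the idea of using one new direction each time a vector is approximated. Our partial actions are related to Markov extensions of positive definite functions on free groups \cite{Bo}.

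The main difficulty is to meet infinitely many approximation requirements with finitely many generators. We fix an isometry $t$ which acts as a shift on a subspace of finite codimension, and we construct an isometry $b$ whose conjugates $t^Nbt^{-N}$ all move a base point by the same small amount. Their rotational parts are prescribed, one after another, on finite dimensional subspaces. A determinant estimate shows that their small translational parts can never be cancelled.

In Appendix \ref{large} we show that the injectivity radius can be made large if finite generation is given up.

\begin{theorem}\label{thick}
Let $p\geq1$ and $c>0$. The group $\OO_\K(p,\infty)$ contains a countable free uniform lattice whose non-trivial elements move every point of $X_p(\K)$ by at least $c$.
\end{theorem}

We do not know whether, for $p=1$, a finitely generated uniform lattice can have positive injectivity radius. Note also that large balls always contain infinitely many points of a coarsely dense orbit, and that no invariant measure is involved in our definition.

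\section{Symmetric spaces of finite rank}

\subsection{Principal angles}
Let $\cH$ be a separable infinite dimensional Hilbert space over $\K$, with scalars acting on the right, and let $o$ be a subspace of dimension $p$. Let $\langle\cdot,\cdot\rangle$ be the Hermitian form obtained by changing the sign of the inner product on $o^\perp$, and put $Q(v)=\langle v,v\rangle$. From now on, orthogonality and linear isometries refer to this form, and a \emph{unit vector} satisfies $Q=\pm1$. We write $P_W$ for the orthogonal projection onto a subspace $W$ such that $\cH=W\oplus W^\perp$.

The group $\OO_\K(p,\infty)$ consists of the bijective linear isometries of $\cH$. The space $X=X_p(\K)$ is the set of $p$-dimensional subspaces on which $Q$ is positive definite. We recall its geometry from \cite{D1}. Given $x,y\in X$, there are an orthonormal basis $(e_i)$ of $x$, an orthonormal family $(v_i)$ in $x^\perp$ and numbers $\alpha_i\geq0$, the \emph{principal angles}, such that
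\begin{equation}\label{angles}
y=\Span\{e_i\cosh\alpha_i+v_i\sinh\alpha_i\mid 1\leq i\leq p\}.
\end{equation}
We normalize the distance by $d(x,y)^2=\sum\alpha_i^2$. Then $X$ is a complete CAT(0) Riemannian Hilbert manifold. As $\alpha$ varies, \eqref{angles} defines an isometric embedding of $\R^p$ into $X$. We shall also use
\begin{equation}\label{delta}
\delta(x,y)=\sum_i\log\cosh\alpha_i\leq\sqrt p\,d(x,y).
\end{equation}

Fix an orthonormal basis $e_1,\dots,e_p$ of $o$ and a number $0<\sigma\leq1$. For an orthonormal family $v=(v_1,\dots,v_p)$ in $o^\perp$, put
\[x(v)=\Span\{e_i\cosh\sigma+v_i\sinh\sigma\mid1\leq i\leq p\}.\]

\begin{lemma}\label{steps}
Let $n$ be a unit vector in $o^\perp$ and let $y\in X$.
\begin{enumerate}[label=(\roman*)]
\item There is $y_0\in X$ orthogonal to $n$ with $d(y,y_0)\leq Q(P_yn)^{1/2}$.
\item If $d(o,y)\geq p\sigma$, there is $v$ with $d(x(v),y)\leq d(o,y)-\sigma/2$. If $y\perp n$, the $v_i$ can be chosen orthogonal to $n$.
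\item Let $f$ be a unit vector orthogonal to $o$ and to the $v_i$, and let $0<\rho\leq1$. Replacing $e_1$ by $e_1\cosh\rho+f\sinh\rho$ in the definition of $x(v)$ moves this point by at most $2\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $n=e\sinh\beta+m\cosh\beta$, where $\beta\geq0$ and $e\in y$, $m\in y^\perp$ are unit vectors. Let $y_0$ be spanned by $y\cap e^\perp$ and $e\cosh\beta+m\sinh\beta$. Then $y_0\perp n$ and $d(y,y_0)=\beta\leq\sinh\beta$.

(ii) Write $y$ as in \eqref{angles}, using a basis $(e_i')$ of $o$ and a family $(v_i')$. If $y\perp n$, do this inside $n^\perp$. Let $v_i$ be the image of $e_i$ under the linear map defined by $e_j'\mapsto v_j'$. Then $x(v)$ is the point with coordinates $(\sigma,\dots,\sigma)$ in the flat given by \eqref{angles}. With $R=d(o,y)\geq p\sigma$, we get
\[d(x(v),y)^2=R^2-2\sigma\sum\alpha_i+p\sigma^2\leq R^2-\sigma R\leq(R-\sigma/2)^2.\]

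(iii) The two subspaces have at most one non-zero principal angle $\alpha$, and $\cosh\alpha=\cosh^2\sigma\cosh\rho-\sinh^2\sigma$. Hence $\alpha\leq2\sinh(\alpha/2)=2\cosh\sigma\sinh(\rho/2)\leq2\rho$.
\end{proof}

\subsection{Expanding operators}
Let $V$ be a linear subspace of $\cH$ containing $o$. A linear map $T\colon V\to V$ is \emph{expanding} if $Q(Tv)\geq Q(v)$ for all $v\in V$. Isometries are expanding. So are orthogonal projections onto subspaces containing $o$, since $Q$ is negative definite on their kernels.

Let $T$ be expanding and let $x\in X$ be contained in $V$. Then $Tx\in X$, and the $p$ singular values of $T\colon x\to Tx$ are at least $1$. We denote by $J(T,x)$ the logarithm of their product, and we put $J(T)=\inf_xJ(T,x)\geq0$. Up to the factor $\dim_\R\K$, the number $J(T,x)$ is the logarithm of a real Jacobian. Therefore $J(T'T,x)=J(T',Tx)+J(T,x)$, and
\begin{equation}\label{super}
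J(T'T)\geq J(T')+J(T).
\end{equation}
By \eqref{angles} we also have $J(P_o,x)=\delta(o,x)$.

The next lemma says that expansion cannot be undone by what happens in an orthogonal negative subspace.

\begin{lemma}\label{sum}
Let $D\subset V$ be a finite dimensional subspace containing $o$, and let $P=P_D$. Let $T$ be expanding with $T=PTP$. Let $\Phi\colon V\to V\cap D^\perp$ be linear with $|Q(\Phi v)|\leq|Q(v-Pv)|$ for all $v$. Then $T+\Phi$ is expanding and $J(T+\Phi)\geq J(T)$.
\end{lemma}

\begin{proof}
Put $q_0=Q(Pv)$, $q_1=Q(Tv)\geq q_0$ and $h=|Q(v-Pv)|$. Then $Q(v)=q_0-h$ and $Q(Tv+\Phi v)\geq q_1-h$, so $T+\Phi$ is expanding. If $Q(v)>0$, then
\[\frac{Q(Tv+\Phi v)}{Q(v)}\geq\frac{q_1-h}{q_0-h}\geq\frac{q_1}{q_0}.\]
By the min-max principle, each singular value of $T+\Phi$ on $x$ is at least the corresponding singular value of $T$ on $Px$.
\end{proof}

\section{Partial actions of the free group}\label{partial}

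\subsection{Admissible pairs}
We label an orthonormal Hilbert basis of $o^\perp$ as
\[n,\qquad u_{i,j}\quad(i\in\Z,\ j\in\N).\]
When $p=1$ the vector $n$ is omitted, and so is everything said about it below. We call $i$ the \emph{height} of $u_{i,j}$. For fixed $j$, the span of the $u_{i,j}$ is a \emph{column}. Let $V$ be the algebraic span of $o$ and of this basis. Put $D=o\oplus n\K$ and $P=P_D$.

Fix $\tau>0$ and define $t\in\OO_\K(p,\infty)$ as follows. It maps $u_{i,j}$ to $u_{i+1,j}$. If $p=1$, it fixes $e_1$. If $p\geq2$, it fixes $e_1,\dots,e_{p-1}$ and
\[te_p=e_p\cosh\tau+n\sinh\tau,\qquad tn=e_p\sinh\tau+n\cosh\tau.\]
In both cases $t$ fixes $e_1$ and preserves $D$ and every column.

A \emph{partial isometry} is a linear isometry between two finite dimensional subspaces of $V$, both containing $o$. Let $(a,b)$ be a pair of partial isometries. We also regard $t,a,b$ as the generators of a free group $F$, and we put $S=\{a,a^{-1},b,b^{-1}\}$. For $s\in S$ let $T(s)=s\circ P_{\dom s}$. Every element of $F$ is a unique reduced word
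\begin{equation}\label{word}
w=t^{j_0}s_1t^{j_1}\cdots s_mt^{j_m},\qquad s_l\in S,\quad j_l\in\Z,
\end{equation}
where $j_l\neq0$ whenever $s_{l+1}=s_l^{-1}$. We associate to it the expanding operator
\[T(w)=t^{j_0}T(s_1)t^{j_1}\cdots T(s_m)t^{j_m}.\]
From now on $\rho=\sigma/20$ and $r=\log\cosh\rho$.

\begin{definition}
The pair $(a,b)$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[label=(\Alph*)]
\item $J(PT(w)P)\geq r$ for every $w\in F$ which is not a power of $t$.
\item $J(PT(w^k)P)\geq(k-1)r$ for every $k\geq1$ and every cyclically reduced word $w$ whose first letter is in $S$.
\end{enumerate}
\end{definition}

Choose distinct basis vectors of height $0$ and call them $f,f',g_0,g_1,\dots,g_p,g_1',\dots,g_p'$. Define $a$ on $D\oplus\Span\{g_i'\}$ by
\begin{equation}\label{a}
ae_i=e_i\cosh\sigma+g_i\sinh\sigma,\qquad ag_i'=e_i\sinh\sigma+g_i\cosh\sigma,\qquad an=g_0.
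\end{equation}
Define $b$ on $D\oplus f'\K$ by
\begin{equation}\label{b}
be_1=e_1\cosh\rho+f\sinh\rho,\qquad bf'=e_1\sinh\rho+f\cosh\rho,\qquad b=\mathrm{id}\text{ on }D\cap e_1^\perp.
\end{equation}

\begin{lemma}\label{start}
The pair defined by \eqref{a} and \eqref{b} is admissible.
\end{lemma}

\begin{proof}
For $s\in S$ put $M_s=\dom(s^{-1})\cap D^\perp$. The four spaces $M_s$ lie at height $0$ and occupy disjoint sets of columns. The image of $T(s)$ is contained in $D\oplus M_s$. Moreover $t^jM_s$ is orthogonal to $D$, and it is orthogonal to $\dom s'$ unless $j=0$ and $s'=s^{-1}$. Since \eqref{word} is reduced, it follows that
\[PT(w)P=t^{j_0}\bigl(PT(s_1)P\bigr)t^{j_1}\cdots\bigl(PT(s_m)P\bigr)t^{j_m}\qquad(m\geq1).\]
By \eqref{super} it suffices to prove $J(PT(s)P)\geq r$ for $s\in S$.

We have $PT(a^{\pm1})P=(\cosh\sigma)P_o$. The operator $PT(b^{\pm1})P$ is $P$ followed by multiplication of the $e_1$-coordinate by $\cosh\rho$. Any $x\in X$ contains a vector $v$ with $P_ov=e_1$, and then $0<Q(v)\leq1$. In all cases
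\[Q(PT(s)Pv)\geq Q(v)+\sinh^2\rho\geq(\cosh^2\rho)\,Q(v).\]
So the largest singular value on $x$ is at least $\cosh\rho$.
\end{proof}

\subsection{Extensions}
We need two ways of extending an admissible pair. The first one enlarges the domains.

\begin{lemma}\label{free}
Let $(a,b)$ be admissible, $s\in S$ and $v\in V$. There is an admissible extension of $(a,b)$ for which $v\in\dom s$.
\end{lemma}

\begin{proof}
Assume $v\notin\dom s$ and let $e$ be the normalized component of $v$ orthogonal to $\dom s$. Then $Q(e)=-1$. Choose a column $C$ orthogonal to $e$ and to the domains of all elements of $S$, and a basis vector $u\in C$. Extend $s$ by $se=u$.

The new operators are $T'(s)=T(s)+\Phi$ and $T'(s^{-1})=T(s^{-1})+\Psi$. Here $\Phi$ maps $e$ to $u$ and vanishes on $e^\perp$, while $\Psi$ maps $u$ to $e$ and vanishes on $u^\perp$. Expand the product $PT'(w)P$. Apart from the powers of $t$, the only factor which does not vanish on $C$ is $\Psi$, and the only one whose image is not orthogonal to $C$ is $\Phi$. Hence a non-zero term involving $\Phi$ or $\Psi$ contains some $\Psi t^j\Phi$. This vanishes for $j\neq0$, and $j=0$ is excluded because $w$ is reduced. Thus $PT'(w)P=PT(w)P$ for all $w$.
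\end{proof}

The second one is the key step. It prescribes a conjugate of $b$ on a subspace where $a$ and $b$ may already be defined.

\begin{proposition}\label{insert}
Let $(a,b)$ be admissible and let $\psi\colon U\to U'$ be a linear isometry between finite dimensional subspaces of $V\cap D^\perp$. There are $N\in\N$ and an admissible extension $(a,b')$ such that $t^Nb't^{-N}=\psi$ on $U$.
\end{proposition}

\begin{proof}
Let $Z$ be the span of the $u_{i,j}$ with $|i|\leq L$, where $L$ is so large that $E=D\oplus Z$ contains $U$, $U'$ and the domains of all elements of $S$. Choose $N>4L$ and put $Y=t^{-N}Z$. Since $Y\perp E$, we may extend $b$ by $t^{-N}\psi t^N$ on $t^{-N}U$. The new operators have the form
\[T'(s)=T(s)+\Phi(s).\]
Here $T(s)$ takes values in $E$ and vanishes on $E^\perp$. The operator $\Phi(s)$ maps $Y$ to itself without increasing $|Q|$ and vanishes on $Y^\perp$. Of course $\Phi(a^{\pm1})=0$.

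Call an exponent $j$ \emph{short} if $|j|\leq2L$, \emph{rising} if $|j-N|\leq2L$, and \emph{falling} if $|j+N|\leq2L$. These three cases exclude each other. Comparing heights, we see that
\begin{equation}\label{heights}
\begin{aligned}
&t^jZ\perp E\ \text{ and }\ t^jY\perp Y&&\text{unless $j$ is short},\\
&t^jY\perp E&&\text{unless $j$ is rising},\\
&t^jE\perp Y&&\text{unless $j$ is falling}.
\end{aligned}
\end{equation}
In the word \eqref{word}, a subword $\beta=s_lt^{j_l}\cdots s_{l'}$ with $l\leq l'$ is \emph{critical} if $j_{l-1}$ is rising, $j_l,\dots,j_{l'-1}$ are short, and $j_{l'}$ is falling. Critical subwords at different positions are disjoint. We distinguish two cases.\\

{\it Case (i): $w$ has no critical subword.} Expand $PT'(w)P$ and suppose that a non-zero term involves some $\Phi(s)$. Take a maximal interval of indices $l,\dots,l'$ at which this term uses $\Phi$. The factor to the right of $t^{j_{l'}}$ takes values in $E$, and the factor to the left of $t^{j_{l-1}}$ vanishes on $E^\perp$. By \eqref{heights} the interval defines a critical subword, a contradiction. Hence
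\begin{equation}\label{same}
PT'(w)P=PT(w)P.
\end{equation}

{\it Case (ii): $w$ has $q\geq1$ critical subwords.} Let $\beta$ be one of them. Its exponents are short, so the mixed terms in $T'(\beta)$ vanish by \eqref{heights}. Thus $T'(\beta)=T(\beta)+\Phi(\beta)$, where $\Phi(\beta)=\Phi(s_l)t^{j_l}\cdots\Phi(s_{l'})$.

In the product $PT'(w)P$, the operator $T'(\beta)$ is applied to vectors of $t^{j_{l'}}(E\oplus Y)$. As $j_{l'}$ is falling, their components in $E$ lie in $D$. On the other side, $j_{l-1}$ is rising, so $t^{j_{l-1}}Z$ is orthogonal to $E\oplus Y$ and is annihilated by the next factor. The product is therefore unchanged if $T'(\beta)$ is replaced by
\[PT(\beta)P+\Phi(\beta).\]
This operator again takes values in $E\oplus Y$ and vanishes on $(E\oplus Y)^\perp$, so the replacement can be made for all critical subwords in turn. Now $\beta$ is not a power of $t$. By condition (A) for the old pair and Lemma \ref{sum}, the new factor is expanding and has $J\geq r$. All other factors are expanding, and \eqref{super} gives
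\begin{equation}\label{count}
J(PT'(w)P)\geq qr.
\end{equation}

Condition (A) follows from \eqref{same} and \eqref{count}. For (B), let $w=s_1t^{j_1}\cdots s_mt^{j_m}$ be cyclically reduced. The exponents $j_1,\dots,j_{km}$ of $w^k$ are $m$-periodic. If $w^k$ has no critical subword, we apply \eqref{same}. Otherwise, the rising and falling exponents around a critical subword are fewer than $m$ places apart, by periodicity. Translating by multiples of $m$ gives at least $k-1$ critical subwords of $w^k$, and we apply \eqref{count}.
\end{proof}

\section{Lattices}

We now pass to the limit. Admissibility will give discreteness. Proposition \ref{insert} will supply enough short elements to walk from $o$ towards any point of $X$. These elements do not let us choose a step in the direction of $n$, so at each step we also turn $n$ away from the target.

Let $F_0$ be the kernel of the homomorphism $F\to\Z$ which sends $t$ to $1$ and $a,b$ to $0$. Theorem \ref{main} will follow from this more precise statement.

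\begin{theorem}\label{precise}
Let $0<\sigma\leq1$, $\tau>0$ and $r=\log\cosh(\sigma/20)$, and let $t$ be as in \S\ref{partial}. There are $a,b\in\OO_\K(p,\infty)$ such that the resulting action of $F$ on $X$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $w$ is not a power of $t$, then $d(o,wo)\geq r/\sqrt p$.
\item If $w$ is not conjugate to a power of $t$, then $d(x,wx)\geq r/\sqrt p$ for all $x\in X$.
\item Every point of $X$ is within distance $(p+1)\sigma$ of $F_0\,o$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call an orthonormal family $(v_0,\dots,v_p)$ in $D^\perp$ a \emph{frame}. By the Gram--Schmidt process, there is a countable set $\mathcal V$ of frames contained in $V$ which is dense among all frames. Start with the pair of Lemma \ref{start}. In one sequence of extensions, apply Lemma \ref{free} for every $s\in S$ and every basis vector of $V$, and apply Proposition \ref{insert} to the map $g_i\mapsto v_i$ for every $v\in\mathcal V$.

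The union of these pairs consists of two bijective linear isometries $a,b$ of $V$. They are bounded with bounded inverses, because the Hilbert norms associated with any two splittings $\cH=x\oplus x^\perp$, $x\in X$, are equivalent. So they extend to elements of $\OO_\K(p,\infty)$.\\

{\it Proof of (i) and (ii).} Let $w\in F$. At a sufficiently late stage, the domains contain the finitely many subspaces met while applying $w$ to $o$ letter by letter. At that stage $T(w)=w$ on $o$. Since $P_o=P_oP$, we get from \eqref{delta}
\[\sqrt p\,d(o,wo)\geq\delta(o,wo)=J\bigl(P_oPT(w)P,o\bigr)\geq J(PT(w)P).\]
Thus (A) gives (i). For (ii) we may conjugate $w$ and assume that it is cyclically reduced with first letter in $S$. Then (B) gives
\[(k-1)r/\sqrt p\leq d(o,w^ko)\leq2d(o,x)+k\,d(x,wx),\]
and we let $k$ tend to infinity.\\

{\it Proof of (iii).} For $v\in\mathcal V$, let $N$ be the integer used for $v$ in Proposition \ref{insert} and put
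\[\gamma_v=t^Nbt^{-N}a\in F_0.\]
The element $t^Nbt^{-N}$ maps $g_i$ to $v_i$. By \eqref{b}, it fixes $e_2,\dots,e_p$ and maps $e_1$ to $e_1\cosh\rho+t^Nf\sinh\rho$. By the choice of $N$, the vector $t^Nf$ is orthogonal to $o$ and to the $v_i$. Writing $x(v)=x(v_1,\dots,v_p)$, we obtain from \eqref{a} and Lemma \ref{steps}(iii)
\begin{equation}\label{move}
d(\gamma_vo,x(v))\leq\sigma/10,\qquad\gamma_vn=v_0.
\end{equation}

Say that $y\in X$ is \emph{good} if $Q(P_yn)^{1/2}\leq\sigma/10$. When $p=1$ every point is declared good. By \eqref{move}, the point $\gamma_v^{-1}y$ is good as soon as $v_0$ is close enough to a unit vector orthogonal to $y$. Such vectors exist in $D^\perp$, so every $F_0$-orbit contains a good point.

Let $y$ be good with $d(o,y)\geq(p+1)\sigma$. Lemma \ref{steps}(i) gives $y_0\perp n$ with $d(y,y_0)\leq\sigma/10$; if $p=1$, take $y_0=y$. By Lemma \ref{steps}(ii) there is an orthonormal family $v_1',\dots,v_p'$ in $D^\perp$ such that
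\[d(x(v'),y)\leq d(o,y_0)-\frac\sigma2+\frac\sigma{10}\leq d(o,y)-\frac{3\sigma}{10}.\]
Complete it to a frame with a vector $v_0'$ orthogonal to $y$. Choose $v\in\mathcal V$ so close to $v'$ that $\gamma_v^{-1}y$ is good and $d(x(v),x(v'))\leq\sigma/10$. By \eqref{move},
\[d(o,\gamma_v^{-1}y)=d(\gamma_vo,y)\leq d(o,y)-\sigma/10.\]
After finitely many such steps we reach a point of $F_0\,y$ within distance $(p+1)\sigma$ of $o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{precise} with $2(p+1)\sigma\leq\varepsilon$. By (i), an element which moves $o$ by less than $r/\sqrt p$ is a power of $t$. A non-trivial power of $t$ maps $u_{0,0}$ to an orthogonal vector. Hence $F$ embeds as a discrete subgroup $\Gamma$. Let $\Gamma_0$ be the image of $F_0$. By (iii), every orbit of $\Gamma_0$ is $\varepsilon$-dense. No non-trivial element of $F_0$ is conjugate to a power of $t$, so (ii) settles the case $p=1$.

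If $p\geq2$, then $d(o,t^ko)=|k|\tau$ for all $k$. So $t^k$ and its conjugates move every point by at least $|k|\tau$, and we can take $c=\min(\tau,r/\sqrt p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{manifolds}]
The map $X\to\Gamma\backslash X$ is a Riemannian covering. The quotient has injectivity radius at least $c/2$ and diameter at most $\varepsilon$. It is a metrizable aspherical manifold with fundamental group $F$, hence it is homotopy equivalent to a bouquet of three circles. The translation lengths of the elements of $\Gamma$ form a countable set, which is an isometry invariant of the quotient and contains $\tau$. As $\tau>0$ is arbitrary, uncountably many isometry types occur.
\end{proof}

\appendix
\section{Lattices with large injectivity radius}\label{large}

We use the function $d_1(x,y)=\sum\alpha_i$. It is a metric: any three points lie in a finite dimensional symmetric subspace, on which $d_1$ is one of the classical invariant Finsler metrics. We have
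\[d\leq d_1\leq\sqrt p\,d,\qquad d_1-p\log2\leq\delta\leq d_1.\]
For $\gamma\in\OO_\K(p,\infty)$, put $\ell(\gamma)=\lim_kd_1(y,\gamma^ky)/k$. This number does not depend on $y$ and is at most $d_1(y,\gamma y)$. Fix $R\geq2p\log2$. A linear isometric action is \emph{$R$-thick} if $\ell(\gamma)\geq R$ for all $\gamma\neq1$.

\begin{lemma}\label{amalgam}
Let a countable group $\Gamma$ have an $R$-thick action on $\cH$, and let $x\in X$ satisfy $\delta(x,\gamma o)\geq R$ for all $\gamma\in\Gamma$. Then the action extends to an $R$-thick action of $\Gamma'=\Gamma*\langle s\rangle$, with $\langle s\rangle\cong\Z$, on a separable space $\cH'\supset\cH$ of the same index $p$, such that $so=x$.
\end{lemma}

\begin{proof}
Consider the Bass--Serre tree with vertex set $\Gamma'/\Gamma$, in which each $g\in\Gamma'$ is an edge from $g\Gamma$ to $gs\Gamma$. Place the copy $g\Gamma\times_\Gamma\cH$ of $\cH$ at the vertex $g\Gamma$. Fix a linear isometry $\iota\colon o\to x$, and along the edge $g$ identify $[gs,v]$ with $[g,\iota v]$ for $v\in o$. Each edge thus carries a positive $p$-dimensional subspace shared by its two vertex spaces.

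To pair vectors from two vertex spaces, move the first one to the space of the second by projecting successively onto the edge subspaces between them. This defines a $\Gamma'$-invariant Hermitian form. Starting from the base vertex, each further vertex adds an orthogonal summand, namely the orthogonal complement in its vertex space of the subspace along which it is attached. These summands are negative definite. Hence the completion $\cH'$ has index $p$.

By construction, the projection between two edge subspaces is the composition of the projections along the path between them. So $\delta$ is additive along such paths. Up to the action of $\Gamma'$, two adjacent edges carry a pair of subspaces of one of the following forms: $\{x,\gamma o\}$, for which $\delta\geq R$; or $\{x,\gamma x\}$ or $\{o,\gamma o\}$ with $\gamma\neq1$, for which $\delta\geq R-p\log2\geq R/2$.

Let $g\in\Gamma'\setminus\{1\}$. If $g$ is conjugate into $\Gamma$, then $\ell(g)\geq R$ by assumption. Otherwise $g$ translates an axis of the tree by some $m\geq1$, and $\ell(g)$ is the sum of the values of $\delta$ on $m$ successive pairs of adjacent edges. If $m\geq2$, this sum is at least $R$. If $m=1$, the edges of the axis are coherently oriented, so the pair has the first form and again $\ell(g)\geq R$.
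\end{proof}

\begin{proof}[Proof of Theorem \ref{thick}]
Take $R\geq\max(2p\log2,c\sqrt p)$ and start with the trivial group acting on $\cH$. We construct an increasing sequence of $R$-thick actions of free groups. At each step we examine one point $x$ of the current symmetric space. If Lemma \ref{amalgam} applies to $x$, we apply it; otherwise we change nothing. In both cases $x$ is afterwards within distance $R+p\log2$ of the orbit of $o$.

By a diagonal enumeration, we can arrange that the examined points are dense in every space which appears. The union of the groups is free. It acts on the completion of the union of the linear spaces, which is isomorphic to $\cH$. The examined points are dense in the corresponding symmetric space, so the orbit of $o$ is coarsely dense. Finally $d(y,\gamma y)\geq\ell(\gamma)/\sqrt p\geq c$ for all $y$ and all $\gamma\neq1$.
\end{proof}

\end{document}
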